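\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}

\newcommand{\RF}{{\mathrm F}}
\newcommand{\GL}{{\mathrm{GL}}}
\newcommand{\Hom}{{\mathrm{Hom}}}
\newcommand{\Ext}{{\mathrm{Ext}}}
\newcommand{\Tor}{{\mathrm{Tor}}}
\newcommand{\IC}{{\mathrm{IC}}}
\newcommand{\Gr}{{\mathrm{Gr}}}
\newcommand{\Wh}{{\mathrm{Wh}}}
\newcommand{\oL}{\operatorname{L}}
\newcommand{\oH}{\operatorname{H}}
\newcommand{\oE}{\operatorname{E}}
\newcommand{\pH}{{}^p\mathcal H}
\newcommand{\CA}{{\mathcal A}}
\newcommand{\CB}{{\mathcal B}}
\newcommand{\CF}{{\mathcal F}}
\newcommand{\CK}{{\mathcal K}}
\newcommand{\CL}{{\mathcal L}}
\newcommand{\CQ}{{\mathcal Q}}
\newcommand{\CS}{{\mathcal S}}
\newcommand{\bM}{{\mathbf M}}
\newcommand{\bP}{{\mathbf P}}
\newcommand{\bW}{{\mathbf W}}
\newcommand{\bk}{{\mathbf k}}
\newcommand{\m}{{\mathfrak m}}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\C}{\mathbb C}
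\newcommand{\G}{\mathbb G}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\abs}[1]{\lvert#1\rvert}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{example}[thm]{Example}
\newtheorem*{remark}{Remark}

\begin{document}

\title{Rankin-Selberg L-functions and higher branching laws}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{22E50}
\keywords{Rankin-Selberg L-function, branching law, theta lift, perverse sheaf}

\begin{abstract}
We determine the dimension of $\Ext^i_{\GL_n(\RF)}(\pi,\sigma)$ for all $i$ and all irreducible representations $\pi$ of $\GL_{n+1}(\RF)$ and $\sigma$ of $\GL_n(\RF)$, where $\RF$ is a non-archimedean local field. It is a multiplicity in the weight filtration of an explicit complex of sheaves whose stalks record the poles of Rankin-Selberg L-functions. The same formula computes derived theta lifts of tensor products to $\GL_1(\RF)$. We also show that the higher branching multiplicities over $\C$ are equal to non-archimedean ones.
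\end{abstract}

\maketitle

\section{Introduction}

Let $\RF$ be a non-archimedean local field. Put $G_n:=\GL_n(\RF)$ and $\nu:=\abs{\det}_\RF$, and embed $G_n$ in the upper left corner of $G_{n+1}$. Representations are smooth and complex, ``$\,^\vee$'' is the contragredient, and ``$\times$'' is normalized parabolic induction. The Weil representation $\omega$ of the dual pair $(G_n,G_1)$ is the Schwartz space $\CS(\RF^n)$, on which $G_n$ acts by
\[
 (g.\phi)(x):=\nu(g)^{-1/2}\phi(g^{-1}x).
\]
Let $\sigma$ be an irreducible representation of $G_n$, and let $\pi$ be an irreducible representation of $G_{n+1}$ or of $G_n$. In these two cases put respectively
\[
 \oE^i(\pi,\sigma):=\Ext^i_{G_n}(\pi,\sigma)\qquad\textrm{and}\qquad \oE^i(\pi,\sigma):=\Ext^i_{G_n}(\pi\otimes\omega,\sigma).
\]
The second space is the linear dual of $\oH_i(G_n,\omega\otimes\pi\otimes\sigma^\vee)$, the $i$-th derived full theta lift of $\pi^\vee\otimes\sigma$ to $G_1$.

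For the dual pair $(G_n,G_n)$, Fang, Sun and Xue \cite{FSX} proved that the singular matrices support a functional on the full theta lift exactly when a Godement-Jacquet L-function has a pole at $s=1/2$. They deduced that the lift is irreducible if there is no pole. Chen, Li, Long, Tang and Zou \cite{CLLTZ} showed that the higher lifts then vanish (see also \cite{Dr}), and asked whether $\oL(s,\pi\times\sigma^\vee)$ controls the spaces $\oE^i(\pi,\sigma)$ in the same way. We show that the poles determine these spaces completely, once they are recorded for all representations with the cuspidal supports of $\pi$ and $\sigma$.

The study of $\oE^i(\pi,\sigma)$ was proposed by Prasad \cite{Pr}, who computed the Euler characteristic. Chan and Savin \cite{CSa} proved vanishing in positive degrees for generic representations. Chan \cite{Ch2} settled the case $i=0$, and described the determination of the higher groups as largely open. Special families are treated in \cite{Qa,CQ}. We will use the following theorem of Chan \cite[Theorem 1.1]{Ch1}. Here a standard module is an induced representation in the order for which the Langlands quotient is a quotient.

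\begin{thm}\label{chan}
Let $\tau$ and $\tau'$ be standard modules of $G_{n+1}$ and $G_n$. Then $\oH_i(G_n,\tau\otimes\tau')$ is one dimensional for $i=0$ and zero for $i>0$.
\end{thm}

Fix an auxiliary finite field $\bk$ and an isomorphism $\Ql\cong\C$, with $\ell$ invertible in $\bk$. Let $V$ and $V'$ be $\bk$-vector spaces graded by the irreducible supercuspidal representations $\rho$ of all the groups $G_m$. We take $\dim V_\rho$ and $\dim V'_\rho$ to be the multiplicities of $\rho$ in the cuspidal supports of $\pi\nu^{1/2}$ and $\sigma$. Let $E$ be the affine space of pairs $(N,N')$ of endomorphisms of $V$ and $V'$ which send degree $\rho$ to degree $\rho\nu^{-1}$. The group $\G$ of pairs of graded automorphisms acts on $E$. By the Langlands classification, its orbits correspond to the pairs of irreducible representations with these cuspidal supports \cite{Ze1,Ze2}. Write $\IC_{\pi,\sigma}$ for the intersection complex of the orbit of $(\pi\nu^{1/2},\sigma)$. Put
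\[
 Z:=\{(N,N',A)\mid (N,N')\in E,\ A:V\rightarrow V'\textrm{ graded},\ AN=N'A\}.
\]
The fibers of the projection $p:Z\rightarrow E$ are vector spaces. Over the orbit of $(\pi\nu^{1/2},\sigma)$, their dimension is the order of the pole of $\oL(s,\pi\times\sigma^\vee)$ at $s=1/2$. Define
\[
 \CK:=p_!\Ql .
\]
Write $\pH^j$ for perverse cohomology, $\Gr^W_m$ for the graded pieces of the weight filtration, and $[\,\cdot:\cdot\,]$ for Jordan-H\"older multiplicities over $\bar\bk$. Our main result is as follows.

\begin{thm}\label{main}
For all irreducible $\pi$ and $\sigma$ as above and all $i\geq0$,
\[
 \dim\oE^i(\pi,\sigma)=\sum_{j\in\Z}\left[\Gr^W_{j-i}\,\pH^j(\CK):\IC_{\pi,\sigma}\right].
\]
\end{thm}

The first consequence answers the question of \cite[Section 1.6]{CLLTZ} mentioned above.

\begin{cor}\label{nopole}
Suppose that one of $\oL(s,\pi\times\sigma^\vee)$ and $\oL(s,\pi^\vee\times\sigma)$ is holomorphic at $s=1/2$. Then $\oE^i(\pi,\sigma)=0$ for all $i>0$, and $\oE^0(\pi,\sigma)\neq0$ if and only if $\pi$ and $\sigma$ are generic.
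\end{cor}

\begin{cor}\label{product}
The polynomial $\sum_i\dim\oE^i(\pi,\sigma)z^i$ is a product over the cuspidal lines $\rho\nu^\Z$. Each factor depends only on the two multisegments of integers which $\pi\nu^{1/2}$ and $\sigma$ define on that line. It does not depend on $\rho$ or on $\RF$.
\end{cor}

\begin{example}\label{binomial}
Let $\pi$ be the product of $r$ copies of the trivial representation of $G_2$. Let $\sigma$ be a product of $2r-1$ unitary characters, exactly $k$ of which are trivial. Then $\dim\oE^i(\pi,\sigma)$ equals $\binom ri$ if $k\geq r$, and equals $0$ if $k<r$.
\end{example}

Theorem \ref{main} has a second form. The dual space $E^*$ consists of the pairs of endomorphisms which send degree $\rho$ to degree $\rho\nu$. Consider the moment map
\[
 \mu(A,B):=(BA,AB)\in E^*,
\]
where $A:V\rightarrow V'$ is graded and $B:V'\rightarrow V$ sends degree $\rho$ to degree $\rho\nu$.

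\begin{prp}\label{moment}
Theorem \ref{main} remains true if $\CK$ is replaced by $\mu_!\Ql$, and $\IC_{\pi,\sigma}$ by the intersection complex of the orbit in $E^*$ given by the Zelevinsky multisegments of $\pi\nu^{1/2}$ and $\sigma$.
\end{prp}

For representations of Arthur type and $i=0$, the moment map occurs in Yun's reformulation of the relevance condition of Gan, Gross and Prasad \cite[Section 4]{GGP}. The principle that a period should correspond to a sheaf which categorifies an L-function is due to Ben-Zvi, Sakellaridis and Venkatesh \cite{BZSV}.

Our method also applies over $\C$. For irreducible Casselman-Wallach representations $\pi$ of $\GL_{n+1}(\C)$ and $\sigma$ of $\GL_n(\C)$, let $\oE^i(\pi,\sigma)$ be the dual of the Schwartz homology $\oH_i(\GL_n(\C),\pi\widehat\otimes\sigma^\vee)$ of \cite{CSu}. Choose pairwise distinct characters $\kappa_a$ ($a\in\C$) of $\RF^\times$ such that $\kappa_{a+1/2}=\kappa_a\nu^{1/2}$, with $\kappa_a=\nu^a$ for real $a$. Let $z^{a_j}\bar z^{b_j}$ be the characters in the Langlands parameter of $\pi$. For a large integer $T$, let $\pi_T$ be the irreducible representation over $\RF$ whose Langlands multisegment is
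\[
 \sum_j\,[\kappa_{b_j-T+1/2},\ \kappa_{a_j+T-1/2}],
\]
and define $\sigma_T$ in the same way. This assignment, including the thickening by $T$, is that of Chan and Wong \cite{CW}. They note that their functor does not apply directly to branching laws, since the restriction is not admissible.

\begin{thm}\label{complex}
Let $\pi$ and $\sigma$ be irreducible Casselman-Wallach representations of $\GL_{n+1}(\C)$ and $\GL_n(\C)$, and let $T$ be sufficiently large. Let $\rho,\rho'$ be supercuspidal representations over $\RF$ which are neither characters nor unramified twists of each other, such that $\pi_T\times\rho$ and $\sigma_T\times\rho'$ are representations of $G_{m+1}$ and $G_m$ for some $m$. Then for all $i\geq 0$,
\[
 \dim\oE^i(\pi,\sigma)=\dim\oE^i(\pi_T\times\rho,\ \sigma_T\times\rho').
\]
\end{thm}

Thus Theorem \ref{main} determines the higher branching laws over $\C$ as well. The equality can also be read in the other direction.

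\begin{example}
If $\pi$ and $\sigma$ are trivial, the left hand side is the $i$-th Betti number of $\mathrm U(n)$, while $\pi_T$ and $\sigma_T$ are Speh representations. The non-archimedean Ext groups therefore have Poincar\'e polynomial $\prod_{j=1}^n(1+z^{2j-1})$. For $n\geq2$ they vanish in degree $2$ but not in degree $3$.
\end{example}

\begin{remark}
Like Zelevinsky's formula for the multiplicities in standard modules, Theorem \ref{main} is a geometric formula. We do not give a closed combinatorial expression for its right hand side in general, and we do not treat the real field.
\end{remark}

To prove Theorem \ref{main}, we write both sides as Tor groups of modules over a quiver Hecke algebra. We then identify both modules with one space of functions with prescribed poles. The two halves of the argument occupy Sections \ref{secrep} and \ref{secgeo}.

\section{A proof of Theorem \ref{main}: zeta integrals}\label{secrep}

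It suffices to treat representations $\pi$ of $G_{n+1}$. Indeed, let $\pi$ be a representation of $G_n$. Choose a character $\chi$ such that the cuspidal line of $\chi\nu^{1/2}$ meets the support of neither $\pi\nu^{1/2}$ nor $\sigma$. There is an exact sequence \cite[4.13]{BZ}
\[
 0\rightarrow\pi\otimes\omega\rightarrow(\chi\times\pi)|_{G_n}\rightarrow\chi\nu^{1/2}\times(\pi|_{G_{n-1}})\rightarrow0 .
\]
By second adjointness, the last term has no Ext groups with $\sigma$. So we may replace $\pi$ by the irreducible representation $\chi\times\pi$, which does not change $E$, $\CK$ or $\IC_{\pi,\sigma}$.

We begin in an abstract setting, which will be used again in Section \ref{secc}. Let $R$ be a complete noetherian local $\C$-algebra with maximal ideal $\m$ and residue field $\C$. Let $e\in R[s]$ be congruent to a power of $s$ modulo $\m$. For every finitely generated $R$-module $X$, the module $X[[s]]$ has no $e$-torsion. This is clear for $X=\C$, and follows in general by d\'evissage and passage to the limit.

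\begin{lem}\label{sat}
Let $0=M_0\subset\dots\subset M_r=M$ be $R[[s]]$-modules. Let $X_j\subset Y_j$ be finitely generated $R$-modules, and let $f_j:M/M_{j-1}\rightarrow Y_j[[s]]$ be a homomorphism which maps $M_j/M_{j-1}$ isomorphically onto $X_j[[s]]$ $(1\leq j\leq r)$. Then $M$ has no $e$-torsion, and
\[
 M=\{x\in M[e^{-1}]\mid f_j(x)\in Y_j[[s]]\textrm{ for all }j\}.
\]
\end{lem}
\begin{proof}
The graded pieces have no $e$-torsion, so $M$ has none. Let $x\in M_j[e^{-1}]$ belong to the right hand side. Since $(Y_j/X_j)[[s]]$ has no $e$-torsion, $f_j(x)$ lies in $X_j[[s]]$. After subtracting an element of $M_j$ we have $x\in M_{j-1}[e^{-1}]$, and we conclude by induction.
\end{proof}

Let $\CA$ be an $R$-algebra which is finitely generated as an $R$-module. Suppose given, for $w$ in a finite set, a power series ring $R_w=\C[[t_1,\dots,t_{r_w}]]$ which is a finite $R$-algebra, and an $\CA\otimes_RR_w$-module $\Delta_w$ which is free of finite rank over $R_w$. Write $\m_w$ for the maximal ideal of $R_w$, $K_w$ for its fraction field, and $\bar\Delta_w:=\Delta_w/\m_w\Delta_w$. We call $(\Delta_w)$ a \emph{standard system} if the following conditions hold.
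\begin{itemize}
\item[(S1)] For some $k\geq1$, the module $\CA^k$ has a finite filtration whose graded pieces are among the $\Delta_w$.
\item[(S2)] For all $v$ and $w$, $\Ext^1_\CA(\Delta_v,\Delta_w)$ is a torsion $R_w$-module.
\end{itemize}

Consider a family of representations of $G_{n+1}\times G_n$,
\[
 I_w(t)=(\delta_1\nu^{u_1}\times\delta_2\nu^{u_2}\times\cdots)\boxtimes(\delta'_1\nu^{u'_1}\times\delta'_2\nu^{u'_2}\times\cdots).
\]
Here $\delta_a,\delta'_b$ are essentially square integrable, $u_a,u'_b$ are linear forms in $t=(t_1,\dots,t_{r_w})$, and both factors of $I_w(0)$ are standard modules. Realize the family on a fixed space. Taylor expansion at $t=0$ turns $I_w(0)\otimes R_w/\m_w^k$ ($k\geq1$) into representations, which we call the jets of the family.

A \emph{realization} of a standard system is an exact $\C$-linear functor $\Pi$ from finite length $\CA$-modules to finite length representations of $G_{n+1}\times G_n$ with the following property: for each $w$, the inverse system $\Pi(\Delta_w/\m_w^k\Delta_w)$ is $R_w$-linearly isomorphic to the system of jets of such a family $I_w$. Fix a realization, and put
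\[
 \oL_w(s,t):=\prod_{a,b}\oL(\tfrac12+s+u_a+u'_b,\ \delta_a\times\delta'_b),\qquad e_w:=\prod\nolimits'(s+u_a+u'_b).
\]
The second product runs over the pairs $(a,b)$ for which $\oL(s,\delta_a\times\delta'_b)$ has a pole at $1/2$. These poles are simple \cite[Theorem 8.2]{JPSS}, so $e_w\oL_w$ is a unit of $R_w[[s]]$. We assume that $e$ is divisible by $e_w$ in $R_w[[s]]$ for every $w$.

Let $U_n\subset G_n$ be the upper triangular unipotent group, with the usual generic character $\psi$. Write $\Wh$ for the functor of $(U_{n+1}\times U_n,\psi\boxtimes\psi^{-1})$-coinvariants. On a finite length $\CA[[s]]$-module $X$ the variable $s$ is nilpotent, so we may twist $\Pi(X)$ by $\nu^s$ and put
\[
 \oH_i(X):=\oH_i(G_n,\Pi(X)\nu^s).
\]
These spaces are finite dimensional, by Theorem \ref{chan} and induction in the Langlands classification.

\begin{lem}\label{tor}
There is a finitely generated right $\CA[[s]]$-module $\bM$ such that $\oH_i(X)\cong\Tor_i^{\CA[[s]]}(\bM,X)$ naturally in $X$. For each $w$, $\bM\otimes_\CA\Delta_w$ is free of rank one over $R_w[[s]]$, and $\Tor_i^\CA(\bM,\Delta_w)=0$ for $i>0$. There is also a finitely generated projective right $\CA$-module $\bW$ such that $\Wh\circ\Pi\cong\bW\otimes_\CA(\,\cdot\,)$.
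\end{lem}
\begin{proof}
Extend $\oH_i$ to finitely generated modules by
\[
 \oH_i(X):=\varprojlim_k\oH_i(X/(\m,s)^kX).
\]
This is again a $\delta$-functor, by the Artin-Rees lemma and the exactness of inverse limits of finite dimensional spaces.

Let $Q$ be a nonzero artinian quotient of $R_w[[s]]$. Then $\Delta_w\otimes_{R_w}Q$ is a successive extension of $\dim Q$ copies of $\bar\Delta_w$. By Theorem \ref{chan}, its higher homology vanishes and its $\oH_0$ has dimension $\dim Q$. This $\oH_0$ is a cyclic $Q$-module, by right exactness and Nakayama's lemma. Hence it is isomorphic to $Q$. In the limit, $\oH_i(\Delta_w[[s]])$ is free of rank one for $i=0$ and zero for $i>0$.

By (S1), the functors $\oH_i$ with $i>0$ vanish on $\CA[[s]]$, and $\bM:=\oH_0(\CA[[s]])$ is finitely generated. So the $\oH_i$ are the derived functors of $\oH_0=\bM\otimes_{\CA[[s]]}(\,\cdot\,)$. The same extension procedure, applied to the exact functor $\Wh\circ\Pi$, gives a finitely generated flat module $\bW$.
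\end{proof}

By Rodier's theorem, $\bW\otimes_\CA\bar\Delta_w$ is one dimensional. Hence $\bW\otimes_\CA\Delta_w$ is free of rank one over $R_w$. Fix a generator and write $\langle\,,\rangle:\bW\times\Delta_w\rightarrow R_w$ for the resulting pairing. Define the right $\CA[[s]]$-module
\begin{equation}\label{defp}
 \bP:=\{f\in\bW[[s]][e^{-1}]\mid e_w\langle f,v\rangle\in R_w[[s]]\textrm{ for all $w$ and all }v\in\Delta_w\}.
\end{equation}
It depends on the realization only through $\bW$ and the polynomials $e_w$.

\begin{lem}\label{pw}
Let $\zeta:\bM[e^{-1}]\rightarrow\bW[[s]][e^{-1}]$ be an isomorphism of $\CA[[s]]$-modules. Suppose that, for every $w$, it carries $\bM\otimes_\CA\Delta_w$ onto $e_w^{-1}(\bW\otimes_\CA\Delta_w)[[s]]$. Then $\zeta$ maps $\bM$ isomorphically onto $\bP$.
\end{lem}
\begin{proof}
Let $(P_j)$ be an increasing filtration of $P:=\CA^k$ as in (S1). By Lemma \ref{tor}, the modules $\bM\otimes_\CA P_j$ form a filtration of $\bM^k$. Suppose that $P_j/P_{j-1}=\Delta_w$. By (S2), the class of the extension
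\[
 0\rightarrow\Delta_w\rightarrow P/P_{j-1}\rightarrow P/P_j\rightarrow0
\]
is killed by some nonzero $d\in R_w$. So multiplication by $d$ on $\Delta_w$ extends to a homomorphism $P/P_{j-1}\rightarrow\Delta_w$. After tensoring with $\bM$, these maps satisfy the hypothesis of Lemma \ref{sat}, with $X_j=dR_w$ and $Y_j=R_w$.

Every homomorphism $\CA\rightarrow\Delta_w$ is given by a vector $v\in\Delta_w$. Therefore $\bM$ is the set of $x\in\bM[e^{-1}]$ such that $x\otimes v\in\bM\otimes_\CA\Delta_w$ for all $w$ and $v$. The map $\zeta$ carries this set onto $\bP$.
\end{proof}

The next argument follows the idea of \cite{FSX} of restricting a normalized zeta integral to compactly supported functions. We apply it in families.

\begin{prp}\label{padic}
For every realization, $\bM\cong\bP$.
\end{prp}
\begin{proof}
For a representation $Y$ of $G_{n+1}\times G_n$, the bottom of the Bernstein-Zelevinsky filtration \cite[Section 3]{BZ} is a natural subspace
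\[
 Y^\circ=(\mathrm{ind}_{U_n}^{G_n}\psi)\otimes Y_{U_{n+1},\psi}\subset Y.
\]
For $v\in Y^\circ$, the function $h\mapsto[(h,h).v]\in\Wh(Y)$ on $U_n\backslash G_n$ is compactly supported. Its integral identifies $\oH_0(G_n,Y^\circ)$ with $\Wh(Y)$. We obtain a natural map $\Wh(Y)\rightarrow\oH_0(G_n,Y)$, and hence a homomorphism
\[
 \iota:\bW[[s]]\rightarrow\bM.
\]

Let $\lambda_t$ be the Whittaker functional on $I_w(t)$ given by the Jacquet integral. It is holomorphic in $t$ and never zero. Its jets give a surjection $\lambda:\bW\otimes_\CA\Delta_w\rightarrow R_w$, which must be an isomorphism. Consider the Rankin-Selberg integral
\begin{equation}\label{zeta}
 \Psi(s,t,v):=\int_{U_n\backslash G_n}\lambda_t((h,h).v)\,\nu(h)^s\,dh,\qquad v\in I_w(t).
\end{equation}
It converges when the real part of $s$ is large, locally uniformly in $t$. The quotient $\Psi/\oL_w$ is holomorphic in $(s,t)$ \cite[Sections 3 and 4]{CPS}. It is nonzero at $(0,0)$, because $I_w(0)$ is standard \cite[Section 9]{JPSS}. Its jets therefore give a surjection
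\[
 z:\bM\otimes_\CA\Delta_w\rightarrow R_w[[s]],
\]
which is an isomorphism by Lemma \ref{tor}.

On a jet $Y$ of $I_w$, the jet of $\Psi$ in the variable $t$ is the integral of the function $\lambda([(h,h).v])\nu(h)^s$. For $v\in Y^\circ$ this is a finite sum, valid for every $s$. It follows that $z\circ\iota=\oL_w^{-1}\lambda$. So $\iota\otimes\Delta_w$ is injective, with image $e_w(\bM\otimes_\CA\Delta_w)$. By (S1) and the five lemma, $\iota$ becomes an isomorphism after inverting $e$. Now apply Lemma \ref{pw} to $\zeta:=\iota^{-1}$.
\end{proof}

We now construct the standard system attached to $V$ and $V'$. A \emph{word} $\mathbf i$ is an ordering of the cuspidal support of $\pi\nu^{1/2}$, followed by an ordering of that of $\sigma$. Let $\CA$ be the tensor product of the two quiver Hecke algebras of type A attached to the graded dimensions of $V$ and $V'$, completed along its grading. It contains idempotents $1_{\mathbf i}$, and commuting elements $x_k$, one for each position in a word. It is finite over its center $R$, which is the completion of $\oH^*(B\G)$.

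We use the following combination of \cite{BuK}, \cite{Lu1} and \cite{BrK,Ro}. The finite length modules over a completed quiver Hecke algebra are equivalent to the finite length representations with the corresponding cuspidal support. The equivalence takes convolution to ``$\times$''. For a single letter $\rho$, it takes a $\C[[x]]$-module $Q$ to $(\rho\otimes Q)\nu^x$. Apply this to the two factors of $\CA$. Then twist the first factor by $\nu^{-1/2}$, and the second by the automorphism $\theta:g\mapsto{}^tg^{-1}$. Call the resulting functor $\Pi$. Recall that $\theta$ preserves the class of standard modules and takes an irreducible representation to its contragredient.

A segment has a module which is free of rank one over $\C[[t]]$, is supported on the increasing word $(\rho,\rho\nu,\dots,\rho\nu^k)$, and on which all $x_j$ act by $t$. It is a quotient of the convolution of its letters. Its truncations correspond to the jets of $\delta\nu^t$, where $\delta$ is the irreducible quotient of $\rho\times\dots\times\rho\nu^k$.

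Now let $w$ be an orbit in $E$, that is, a pair of multisegments. Let $R_w$ have one variable for each segment. Let $\Delta_w$ be the convolution of the segment modules, taken on each side in decreasing lexicographic order. Let $L_w$ be the simple quotient of $\bar\Delta_w$. If $w$ is the orbit of $(\pi\nu^{1/2},\sigma)$, then $\Pi(L_w)=\pi\boxtimes\sigma^\vee$.

A \emph{shuffle} $y$ of $w$ is an interleaving of the increasing words of its segments, on each side, in which every letter remembers its segment. It determines a word $\mathbf i(y)$, and for each position $k$ a variable $t_{y,k}$ of $R_w$.

\begin{lem}\label{klr}
The modules $\Delta_w$ form a standard system, and $\Pi$ is a realization of it. The module $\Delta_w\otimes_{R_w}K_w$ is simple over $\CA\otimes_RK_w$. It has a basis $(v_y)$ indexed by the shuffles of $w$, with $1_{\mathbf i(y)}v_y=v_y$ and $x_kv_y=t_{y,k}v_y$.
\end{lem}
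\begin{proof}
The weights of a convolution are given by the shuffles. Over $K_w$ they are distinct, which gives the basis. The intertwining element \cite[Section 1.3]{KKK} which exchanges two adjacent letters from different segments is invertible on the corresponding weight lines, since the two variables differ. Such exchanges connect all shuffles. So $\Delta_w\otimes K_w$ is simple. By Frobenius reciprocity it does not depend on the order of the segments.

We use the results of \cite[Section 3]{BKM} for the lexicographic convex order; see also \cite{Ka}. The module $\Delta_w$ is a direct sum of copies of the completed standard module of that paper, and projective modules are filtered by those standard modules. This gives (S1) when $k$ is sufficiently divisible. Let $\nabla_w$ be the convolution in the opposite order. Its fiber $\bar\nabla_w$ is the proper costandard module, so $\Ext^1_\CA(\Delta_v,\bar\nabla_w)=0$ by the same reference. By d\'evissage and passage to the limit, $\Ext^1_\CA(\Delta_v,\nabla_w)=0$. Since $\nabla_w\otimes K_w\cong\Delta_w\otimes K_w$, we get (S2).

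Finally, $\Pi$ is a realization because the equivalence respects products.
\end{proof}

Let $[\rho\nu^a,\rho\nu^b]$ be a segment of $V$ and $[\rho\nu^c,\rho\nu^d]$ a segment of $V'$, with $a,b,c,d\in\Z$ and with variables $t$ and $t'$. By \cite[Theorem 8.2]{JPSS}, they contribute a factor to $e_w$ exactly when
\begin{equation}\label{pole}
 a\leq c\leq b\leq d,
\end{equation}
and the factor is $s+t-t'$. Segments on different lines contribute nothing. Condition \eqref{pole} is also the condition for a nonzero graded map $A$ with $AN=N'A$ to exist between the two segments. Such a map is unique up to a scalar.

Let $\G_m$ act on $A$ by inverse scaling, and write $\oH^*(B\G_m)=\C[s]$. Choose a point $N_w$ in the orbit $w$, decomposed into segments, and let $\T_w\subset\G$ be the torus which scales the segments. We have just shown that
\begin{equation}\label{euler}
 \textrm{$e_w$ is, up to sign, the $(\T_w\times\G_m)$-equivariant Euler class of $p^{-1}(N_w)$.}
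\end{equation}
We take for $e$ the Euler class of the space of all graded maps $V\rightarrow V'$, with the sign which makes it monic. It is divisible by every $e_w$. Since $\Ext^i_{G_n}(\pi,\sigma)$ is dual to $\oH_i(G_n,\pi\otimes\sigma^\vee)$, Lemma \ref{tor} and Proposition \ref{padic} give
\begin{equation}\label{half}
 \dim\oE^i(\pi,\sigma)=\dim\Tor_i^{\CA[[s]]}(\bP,L_w).
\end{equation}
Here $w$ is the orbit of $(\pi\nu^{1/2},\sigma)$, and $s$ acts on $L_w$ by zero.

\section{A proof of Theorem \ref{main}: weights}\label{secgeo}

We keep the algebra $\CA$ just constructed. All complexes on $E$ are equivariant for $\G\times\G_m$, where $\G_m$ acts trivially on $E$. Ext groups are equivariant and are taken over $\bar\bk$, so that Frobenius acts on them. Write $j_w$ for the inclusion of the orbit $w$, and $\IC_w$ for its intersection complex.

Let $\widetilde E_{\mathbf i}$ be the variety of points $(N,N')\in E$ together with stable complete graded flags in $V$ and $V'$ of type $\mathbf i$. It is a vector bundle over the flag variety of $\G$. Let $\CL$ be the sum over $\mathbf i$ of the direct images on $E$ of the constant sheaves, normalized to be self-dual and pure of weight $0$. We use the following facts.
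\begin{itemize}
\item The stabilizers in $\G$ are connected. Over $\bar\bk$, $\CL$ is a sum of shifts of the $\IC_w$, and all of them occur. Their stalks and costalks are pure \cite[Sections 9 and 10]{Lu2}.
\item The completion of $\Ext^*(\CL,\CL)^{\mathrm{op}}$ is $\CA[[s]]$, and the $x_k$ are the Chern classes of the tautological line bundles \cite{VV,Ro}.
\end{itemize}
For a complex $\CF$, let $M(\CF)$ be the completion of $\Ext^*(\CF,\CL)$. It is a right $\CA[[s]]$-module, and the $M(\IC_w)$ are the indecomposable projective ones.

Let $\CB_w$ be the variety of flags which are stable under $N_w$. Its $\T_w$-fixed points are the shuffles of $w$, and its cohomology is pure. So the stalk $\oH^*(\CB_w)$ of $\CL$ has the same formal character as $\bar\Delta_w$. Both families are unitriangular in the simple modules for the closure order \cite{Ze1,Ze2}, and the formal characters of the simple modules are linearly independent. Hence the two labelings of the simple modules agree:
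\begin{equation}\label{label}
 \dim M(\IC_v)\otimes_{\CA[[s]]}L_w=\delta_{v,w}.
\end{equation}

It also follows that the simple module of the open orbit occurs once in every $\bar\Delta_w$, because its intersection complex is constant. Thus the projective modules $M(\Ql)$ and $\bW[[s]]$ both give a line when tensored with any $\bar\Delta_w$. The $\bar\Delta_w$ span the Grothendieck group, so these projective modules are isomorphic. The same holds without the factor $\G_m$, and we identify
\[
 \bW=\bigoplus_{\mathbf i}\oH^*_\G(\widetilde E_{\mathbf i})^\wedge=\bigoplus_{\mathbf i}\C[[x_1,x_2,\dots]],\qquad \bW[[s]]=M(\Ql).
\]
For $f=(f_{\mathbf i})\in\bW[[s]][e^{-1}]$ and a shuffle $y$ of $w$, let $f|_y\in R_w[[s]][e^{-1}]$ be obtained from $f_{\mathbf i(y)}$ by the substitution $x_k=t_{y,k}$. Geometrically, this is restriction to the fixed point $y$.

\begin{lem}\label{explicit}
An element $f\in\bW[[s]][e^{-1}]$ lies in $\bP$ if and only if $e_wf|_y\in R_w[[s]]$ for all $w$ and all shuffles $y$ of $w$.
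\end{lem}
\begin{proof}
By Lemma \ref{klr}, $\langle f,v_y\rangle=c_y\,f|_y$, where $c_y\in K_w$ does not depend on $f$. The vectors of $\Delta_w\otimes K_w$ which are orthogonal to $\bW$ form a proper submodule, which is therefore zero. Hence $c_y\neq0$.

For nonzero $d\in R_w$, the module $(R_w/d)[[s]]$ has no $e$-torsion. So an element of $R_w[[s]][e^{-1}]$ lies in $R_w[[s]]$ as soon as its product with $d$ does. We may thus clear denominators in $R_w$ when passing between the $v_y$ and the vectors of $\Delta_w$, and the lemma follows from \eqref{defp}.
\end{proof}

\begin{lem}\label{pure}
Let $\CF$ be a complex whose stalks are pure of weight $0$. Then $\Ext^k(\CF,\CL)$ is pure of weight $k$. Moreover $M(\CF)$ has a filtration, natural in $\CF$, whose graded pieces are the completions of the spaces $\Ext^*(j_w^*\CF,j_w^!\CL)$.
\end{lem}
\begin{proof}
There is a spectral sequence converging to $\Ext^*(j_w^*\CF,j_w^!\CL)$. It starts from the cohomology of the classifying space of the stabilizer, tensored with the space of linear maps between the cohomologies of the two stalks. All of these are pure, so $\Ext^k(j_w^*\CF,j_w^!\CL)$ is pure of weight $k$.

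Now exhaust $E$ by open subsets, adding one orbit at a time. In the resulting long exact sequences the connecting maps vanish, because they preserve the weight and raise the degree. The required filtration is given by the kernels of the restrictions to these open subsets.
\end{proof}

The lemma applies to $\CK$, whose stalks have the form $\Ql(-h)[-2h]$.

\begin{prp}\label{geom}
As right $\CA[[s]]$-modules, $M(\CK)\cong\bP$.
\end{prp}
\begin{proof}
Restriction to the zero section of $Z$ gives a morphism $\CK\rightarrow\Ql$, and hence a homomorphism $\bW[[s]]\rightarrow M(\CK)$. Let $X_w$ be the completed $\G$-equivariant cohomology of $j_w^!\CL$. By Lemma \ref{pure}, both modules have graded pieces $X_w[[s]]$. On these pieces the homomorphism is multiplication by the Euler class of the vector bundle $p^{-1}(w)$, which divides $e$. So we may identify
\[
 M(\CK)[e^{-1}]=\bW[[s]][e^{-1}].
\]

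Take the stalk of a morphism $\CK\rightarrow\CL[k]$ at $N_w$, and then restrict it to the $\T_w$-fixed points of $\CB_w$. This defines a homomorphism
\[
 f_w:M(\CK)\rightarrow Y_w[[s]],\qquad Y_w:=\bigoplus_yR_w.
\]
By \eqref{euler}, it is given by $f\mapsto\pm(e_wf|_y)_y$ under the above identification. It kills the morphisms which vanish on an open set containing $w$. On the graded piece of $w$ it is the $s$-linear extension of the composition
\begin{equation}\label{inj}
 X_w\rightarrow\oH^*_{\T_w}((j_w^!\CL)_{N_w})^\wedge\rightarrow\oH^*_{\T_w}(\CB_w)^\wedge\rightarrow Y_w.
\end{equation}

We claim that \eqref{inj} is injective. The first arrow is injective, since $\T_w$ is a maximal torus of the connected stabilizer. Its target is free over $R_w$, by purity. The normal space to the orbit at $N_w$ is a sum of extension groups between segments. A segment has no self-extension, so $N_w$ is the only fixed point in a $\T_w$-stable transversal slice. By the localization theorem, the second and third arrows become isomorphisms over $K_w$. This proves the claim.

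By Lemma \ref{sat}, $M(\CK)$ is the set of $f$ such that $e_wf|_y\in R_w[[s]]$ for all $w$ and $y$. This set is $\bP$, by Lemma \ref{explicit}.
\end{proof}

It remains to show that the weight complex of $\CK$, in the sense of Bondarko \cite{Bo}, gives a minimal projective resolution of $M(\CK)$.

\begin{lem}\label{weights}
For all $w$ and $i$, the dimension of $\Tor_i^{\CA[[s]]}(M(\CK),L_w)$ equals
\[
 m_i(w):=\sum_j\left[\Gr^W_{j-i}\,\pH^j(\CK):\IC_w\right].
\]
\end{lem}
\begin{proof}
The complex $\CK$ is a successive extension of the complexes $\Gr^W_m\pH^j(\CK)[-j]$, which are pure of weight $m-j\leq0$. An extension of one pure complex by another splits if the subobject has the larger weight. It splits over $\bar\bk$ if the two weights are equal \cite[5.1.15]{BBD}. We may therefore reorder the pieces by weight. This gives distinguished triangles
\[
 \CK_{i+1}\rightarrow\CK_i\rightarrow\CQ_i[-i]\rightarrow\CK_{i+1}[1]\qquad(i\geq0),
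\]
where $\CK_0=\CK$, $\CK_i=0$ for large $i$, and $\CQ_i$ is pure of weight $0$. Over $\bar\bk$, the complex $\CQ_i$ is a sum of shifted intersection complexes, in which $\IC_w$ occurs $m_i(w)$ times. In particular $M(\CQ_i)$ is projective. The stalks of $\CQ_i$ are pure of weight $0$.

The triangles give morphisms $\CQ_i\rightarrow\CQ_{i+1}$, and a spectral sequence with terms $\Ext^{k+i}(\CQ_i,\CL)$ converging to $\Ext^k(\CK,\CL)$. By Lemma \ref{pure}, such a term has weight $k+i$, and the abutment has weight $k$. The differential $d_r$ raises $k$ by one and lowers $i$ by $r$, so it vanishes for $r>1$. Only terms with $i=0$ can contribute to the abutment. Hence
\[
 \cdots\rightarrow M(\CQ_1)\rightarrow M(\CQ_0)\rightarrow M(\CK)\rightarrow0
\]
is a projective resolution.

By construction, the total length of the perverse cohomology of $\CK$ is the sum of those of the $\CQ_i$. So all connecting maps of the triangles vanish on perverse cohomology, and so do the morphisms $\CQ_i\rightarrow\CQ_{i+1}$. Their components between shifted intersection complexes therefore have positive degree, and act by zero on simple modules. Thus the differentials of the resolution vanish after tensoring with $L_w$. The lemma follows from \eqref{label}.
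\end{proof}

Theorem \ref{main} now follows from \eqref{half}, Proposition \ref{geom} and Lemma \ref{weights}.

\section{Proofs of the corollaries and of Proposition \ref{moment}}

\begin{proof}[Proof of Corollary \ref{nopole}]
The automorphism $\theta$ preserves $\omega$, by the Fourier transform. So $\oE^i(\pi,\sigma)\cong\oE^i(\pi^\vee,\sigma^\vee)$, and we may assume that $\oL(s,\pi\times\sigma^\vee)$ is holomorphic at $1/2$. By semicontinuity, the fibers of $p$ are zero over an invariant open neighborhood of the orbit of $(\pi\nu^{1/2},\sigma)$. There $\CK$ is the constant sheaf. Its only constituent is the intersection complex of the open orbit, and this occurs with $i=0$. The open orbit corresponds to the generic pair.
\end{proof}

\begin{proof}[Proof of Corollary \ref{product}]
The map $p$ is a product over the cuspidal lines, and so is the orbit. Each factor is defined by two multisegments of integers. Perverse degrees and weights are additive under external tensor products.
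\end{proof}

\begin{proof}[Proof of Proposition \ref{moment}]
For fixed $A$, the equation of $Z$ is linear in $(N,N')$. The transpose of this linear map is $B\mapsto(BA,-AB)$. Hence the Fourier-Deligne transform of $\CK$ is
\[
 \mu_!\Ql(-c)[-2c][\dim E]
\]
for some integer $c$, up to changes of sign which preserve all orbits. The transform preserves perverse degrees and raises weights by $\dim E$. It thus lowers the difference between degree and weight by $\dim E$, exactly as the displayed twist and shifts do. On the intersection complexes it acts by the Zelevinsky involution \cite{EM}.
\end{proof}

\begin{proof}[Proof of Example \ref{binomial}]
Here $E$ is the space of $r\times r$ matrices $N$, and the orbit is $\{0\}$. The variety $Z$ is defined by $AN=0$, where $A$ is a $k\times r$ matrix. Stratify $Z$ by the rank $c$ of $A$. The stratum of rank $c$ fibers over
\[
 \{(N,H)\mid H\textrm{ is a subspace of codimension $c$ containing the image of }N\},
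\]
and the cohomology of the fibers forms constant sheaves. This variety is a small resolution of the locus of matrices of corank at least $c$. So the stratum contributes only the intersection complex of that locus.

Thus only $c=r$ matters. That stratum is the variety of injective $k\times r$ matrices, which is empty if $k<r$. If $k\geq r$, its cohomology is an exterior algebra on $r$ generators, and the weight of each generator exceeds its degree by one. Poincar\'e duality gives the result.
\end{proof}

\section{A proof of Theorem \ref{complex}}\label{secc}

In this section $G_n$, $\nu$ and $\omega$ refer to the field $\C$, with $\nu(z)=z\bar z$, and tensor products of representations are completed. We use the following properties of Schwartz homology from \cite[Sections 7 and 8]{CSu}: it equals relative Lie algebra homology, it satisfies Shapiro's lemma, and Borel's lemma describes Schwartz sections along a closed submanifold. Put
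\[
 \mathrm B(\tau,\tau'):=\oH_*(G_n,\tau\otimes\tau'),\qquad\mathrm J(\tau,\tau'):=\oH_*(G_n,\tau\otimes\tau'\otimes\omega).
\]
Here $\tau'$ is a representation of $G_n$, and $\tau$ is a representation of $G_{n+1}$ or of $G_n$ respectively. Call $a$ the exponent of the character $z^a\bar z^b$. The next two lemmas adapt the method of \cite{MW} and \cite{Ch1}. The latter paper treats $\mathrm J$ in degree zero; see also \cite{WZ} for archimedean homological branching laws.

\begin{lem}\label{mackey}
Let $\chi$ be a character of exponent $a$. Let $\tau'$ be a principal series of $G_n$ with exponents $a'_j$, such that $a+a'_j+\frac12\notin\Z_{\leq0}$ for all $j$. Then
\[
 \mathrm B(\chi\times\tau,\tau')\cong\mathrm J(\tau,\tau')\qquad\textrm{and}\qquad\mathrm J(\chi\times\tau,\tau')\cong\mathrm B(\tau',\tau),
\]
where $\tau$ is a principal series of $G_n$ or of $G_{n-1}$ respectively.
\end{lem}
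\begin{proof}
In the first case, $\chi\times\tau$ is a space of sections over the lines $l\subset\C^{n+1}$. The Schwartz sections over the open set $\{l\not\subset\C^n\}$ form $\tau\otimes\omega$.

In the second case, use the Fourier transform to view $(\chi\times\tau)\otimes\omega$ as a space of Schwartz sections over the pairs $(l,x)$, where $l\subset\C^n$ is a line and $x$ is a linear form on $\C^n$. The open set $\{x|_l\neq0\}$ is one orbit, with stabilizer $G_{n-1}$. Its sections form the Schwartz induction of $\tau$, which contributes $\mathrm B(\tau',\tau)$ by Shapiro's lemma.

In both cases the conormal space of the closed complement is $l$. By Borel's lemma, the quotient by the sections over the open set has a complete filtration with graded pieces $\xi\times Y$. Here $Y$ is a representation of $G_{n-1}$, and $\xi=\chi\nu^{1/2}z^k\bar z^{k'}$ with $k,k'\geq0$.

Let $\alpha=a+\frac12+k$ be the exponent of $\xi$. Let $C$ be the central element of the holomorphic enveloping algebra whose Harish-Chandra image is $\prod_j(x_j-\alpha)$. It kills $\xi\times Y$. Its antipode acts on $\tau'$ by the scalar $\prod_j(-a'_j-\alpha)$, which is nonzero. By Wigner's lemma, $(\xi\times Y)\otimes\tau'$ has no homology. The relative Lie algebra complex of the whole quotient is then the limit of a surjective system of acyclic complexes, so it is acyclic.
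\end{proof}

A principal series $\chi_1\times\chi_2\times\cdots$ is isomorphic to a standard module if no quotient $\chi_j/\chi_i$ with $i<j$ has the form $z^k\bar z^{k'}$ with integers $k,k'\geq1$. Indeed, any two such orderings differ by exchanges of adjacent characters whose product is irreducible.

\begin{lem}\label{standard}
Theorem \ref{chan} holds over $\C$.
\end{lem}
\begin{proof}
By the second isomorphism of Lemma \ref{mackey}, with $\chi$ in general position, it suffices to show that $\mathrm J(\tau,\tau')$ is a line in degree zero when $\tau$ and $\tau'$ are standard. We use induction on the number of pairs of exponents with $a_i+a'_j\in\frac12+\Z$. If there is none, Lemma \ref{mackey} removes all the characters, one at a time.

Otherwise, choose a coset $c$ of $\Z$ which contains some $a_i$ and such that $\frac12-c$ contains some $a'_j$. Let $a$ be the largest such $a_i$, and $a'$ the smallest such $a'_j$. Applying $\theta$ and exchanging $\tau$ and $\tau'$ if necessary, we may assume that $a+a'>0$. We can write $\tau=\chi\times\tau_0$, where $\chi$ has exponent $a$ and $\tau_0$ is standard. For a character $\chi_0$ in general position, Lemma \ref{mackey} gives
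\[
 \mathrm J(\tau,\tau')\cong\mathrm B(\tau',\tau_0)\cong\mathrm J(\chi_0\times\tau_0,\tau').
\]
The induction hypothesis applies to the last term.
\end{proof}

Realizations over $\C$ are defined as in Section \ref{secrep}, with Casselman-Wallach representations and Hausdorff Whittaker coinvariants. The functor $\Wh$ is exact \cite{CHM}. On a principal series it is one dimensional, and its dual is spanned by the Jacquet integral, which is holomorphic in the parameters \cite[Theorem 15.4.1]{Wa}. In view of Lemma \ref{standard}, Lemmas \ref{tor} and \ref{pw} hold over $\C$ with the same proofs.

We now choose a standard system. Put $\g:=\mathfrak{gl}_{n+1}\oplus\mathfrak{gl}_n$. List the characters of $\pi$, and then those of $\sigma$, as $z^{\lambda_j}\bar z^{w_{0,j}}$ ($1\leq j\leq2n+1$). Order each of the two lists so that $\lambda$ is dominant, and so that $w_{0,j}$ is weakly increasing on the indices which share a value of $\lambda_j$. Let $w$ run over the Weyl group conjugates of $w_0$ for which $\lambda-w$ has integer entries.

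Let $R=R_w=\C[[t_1,\dots,t_{2n+1}]]$. For a weight $\gamma$, let $\mathrm M(\gamma)$ be the Verma module over $R$ with highest weight $\gamma+t-\varrho$, where $\varrho$ is half the sum of the positive roots. Consider the block of the deformed category $\mathcal O$ which contains the modules $\mathrm M(w)$. The following facts are in \cite{So,Fi}.
\begin{itemize}
\item The block has a projective generator filtered by the $\mathrm M(w)$. It is thus the category of finitely generated modules over an algebra $\CA$ which is finite and free over $R$.
\item Over the fraction field of $R$ the block is semisimple, and the $\mathrm M(w)$ are its pairwise distinct absolutely simple objects.
\item If $\gamma$ is dominant, then $\mathrm M(\gamma)$ is projective.
\end{itemize}
So the modules $\Delta_w:=\mathrm M(w)$ form a standard system. Given a realization, we take $e:=\prod_we_w$.

\begin{prp}\label{arch}
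For every realization of this standard system over $\C$, $\bM\cong\bP$.
\end{prp}
\begin{proof}
The integral \eqref{zeta} converges when the real part of $s$ is large, locally uniformly in $t$. For each $t$, the quotient $\Psi/\oL_w$ is an entire family of continuous functionals, and it is nonzero at $(s,t)=(0,0)$ \cite[Theorems 2.1, 2.3 and 2.6]{Ja}. By Hartogs' lemma it is holomorphic in $(s,t)$. Its Taylor coefficients are continuous, by the Banach-Steinhaus theorem. As in Proposition \ref{padic}, $\Psi$ therefore gives isomorphisms
\[
 \zeta_w:\bM\otimes_\CA\Delta_w\rightarrow e_w^{-1}(\bW\otimes_\CA\Delta_w)[[s]].
\]

By generic semisimplicity, the $\zeta_w$ come from an $\CA$-linear isomorphism $\zeta$ between $\bM$ and $\bW[[s]]$ over the fraction field of $R[[s]]$. By (S1), both modules are free over $R[[s]]$, and the determinant of $\zeta$ is a unit of $R[[s]][e^{-1}]$. In order to apply Lemma \ref{pw}, it thus suffices to show that $e\zeta(\bM)\subset\bW[[s]]$.

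Embed $\CA$ in a finite direct sum $D$ of modules $\Delta_w$, so that $\bW\subset\bW\otimes_\CA D$. Put $Y:=\Pi(D/\m^kD)$, and let $Y'\subset Y$ be the image of $\Pi(\CA/\m^k\CA)$. In the range of convergence, the jet of $\Psi$ on $Y$ is the integral of $[(h,h).v]\nu(h)^s\in\Wh(Y)$. So it maps $Y'$ into $\Wh(Y')$. By analytic continuation, the Taylor expansion of $e\Psi$ at $s=0$ maps $Y'$ into $\Wh(Y')[[s]]$. Hence
\[
 e\zeta(\bM)\subset\bW[[s]]+\m^k(\bW\otimes_\CA D)[[s]]\qquad\textrm{for all }k.
\]
Krull's intersection theorem completes the proof.
\end{proof}

Let $L$ be the simple quotient of $\mathrm M(w_0)$. Choose $T$ so that $2T-1$ exceeds the absolute values of all differences between entries of $\lambda$ and $w_0$. In the next lemma, the family attached to a list of $2n+1$ representations is the product of the first $n+1$, tensored with the $\theta$-twist of the product of the last $n$.

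\begin{lem}\label{two}
This standard system has the following two realizations.
\begin{itemize}
\item[(a)] A realization $\Pi_\C$ over $\C$ with $\Pi_\C(L)=\pi\boxtimes\sigma^\vee$, in which $I_w(t)$ is attached to the characters $z^{\lambda_j}\bar z^{w_j}\nu^{t_j}$.
\item[(b)] A realization $\Pi_\RF$ over $\RF$ with $\Pi_\RF(L)=(\pi_T\times\rho)\boxtimes(\sigma_T\times\rho')^\vee$. Here $I_w(t)$ is attached to the essentially square integrable representations with segments $[\kappa_{w_j-T+1/2},\kappa_{\lambda_j+T-1/2}]$, twisted by $\abs{\det}_\RF^{t_j}$, with $\rho$ and $\rho'$ appended to the two products.
\end{itemize}
\end{lem}
\begin{proof}
Both functors are deformations of known ones. A deformation of the second was studied by Fujita \cite{Fu}.

(a) The complexified Lie algebra of $G_{n+1}\times G_n$ is $\g\oplus\g$. That of its maximal compact subgroup $K$ consists of the pairs $(x,-{}^tx)$. For $X$ of finite length in the block, take the $K$-finite part of the linear dual of $\mathrm M(\lambda)\otimes_RX$. Its multiplicity spaces have the form
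\[
 \Hom_{\g,R}(Q\otimes\mathrm M(\lambda),X^*),
\]
where $Q$ is finite dimensional and $X^*$ is the dual of $X$ in category $\mathcal O$. These spaces are finite dimensional. They are exact in $X$, because $Q\otimes\mathrm M(\lambda)$ is projective. We thus obtain a Harish-Chandra module. Take the Casselman-Wallach globalization of its contragredient, and twist the second factor by $\theta$. This defines $\Pi_\C(X)$.

For $X=\mathrm M(w)/\m^k\mathrm M(w)$, the module $\mathrm M(\lambda)\otimes_RX$ is induced from the character $(\lambda+t-\varrho,w+t-\varrho)$ of the Borel subalgebra, with values in $R/\m^k$. Its $K$-finite dual is the principal series induced from the dual of this module. Taking the contragredient gives the asserted jet. The fiber $I_w(0)$ is standard, since $\lambda$ is dominant. With our ordering of $w_0$, the representation $\Pi_\C(L)$ is irreducible \cite{BG}, \cite[6.26]{Jn}. So it is the Langlands quotient of $I_{w_0}(0)$.

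(b) Put $l_j:=\lambda_j-w_j+2T>0$. Let $d$ be the sum of the first $n+1$ of these numbers, and $d'$ the sum of the others. They do not depend on $w$. Take the coinvariants of
\[
 X\otimes(\C^{n+1})^{\otimes d}\otimes(\C^n)^{\otimes d'}
\]
under the lower nilpotent subalgebra, and then the part of weight $\lambda+(2T,\dots,2T)+t-\varrho$. This is exact in $X$, because the Verma module of that highest weight is projective. By \cite{AS}, two degenerate affine Hecke algebras act on the result, through permutations and Jucys-Murphy operators.

For $X=\mathrm M(w)$, the result is $R$ tensored with the weight space of weight $(l_j)$ in the tensor space. As a module over the symmetric groups it is induced from the vector
\[
 v\otimes\epsilon_1^{\otimes l_1}\otimes\epsilon_2^{\otimes l_2}\otimes\cdots,
\]
where $v$ is the highest weight vector and $(\epsilon_j)$ is the standard basis. The computation of \cite{AS} is valid over $R$. After adding a constant to the Jucys-Murphy operators, it shows that this vector is a common eigenvector, with eigenvalues
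\[
 w_j+t_j-T+\tfrac12,\quad w_j+t_j-T+\tfrac32,\quad\dots,\quad\lambda_j+t_j+T-\tfrac12
\]
along the $j$-th block. So the module is induced from the deformed segment modules.

Pass to quiver Hecke algebras by \cite{BrK,Ro}, labeling the eigenvalue $a$ by $\kappa_a$, and then to representations over $\RF$ by the equivalence of Section \ref{secrep}. Multiply the two factors by $\rho$ and $\rho'$, and twist the second by $\theta$. This defines $\Pi_\RF$. The fibers are standard, since $\lambda$ is dominant. With our ordering of $w_0$, the representation $\Pi_\RF(L)$ is irreducible by \cite{Su}, so it is the Langlands quotient.
\end{proof}

We compare the two realizations. Let $j\leq n+1<k$. Over $\C$, the pair $(j,k)$ contributes the factor $s+t_j-t_k$ to $e_w$ exactly when
\[
 \lambda_k-\lambda_j-\tfrac12\in\Z_{\geq0}\qquad\textrm{and}\qquad w_k-w_j-\tfrac12\in\Z_{\geq0}.
\]
Over $\RF$, these are the two outer inequalities of \eqref{pole}. The middle inequality holds by the choice of $T$, and $\rho,\rho'$ contribute no pole. So the two realizations have the same polynomials $e_w$.

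The two projective modules $\bW$ are isomorphic, because both give a line when tensored with any $\bar\Delta_w$, and these modules span the Grothendieck group. Hence \eqref{defp} defines the same module $\bP$ in both cases. By Lemma \ref{tor} and Propositions \ref{padic} and \ref{arch}, both sides of the equality in Theorem \ref{complex} are equal to $\dim\Tor_i^{\CA[[s]]}(\bP,L)$. This proves the theorem.

\end{document}
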